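\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bK}{\mathbf{K}}
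\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Orlov's conjecture for surfaces over arbitrary fields]{Determinantal curves and Orlov's rationality conjecture for surfaces over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 14F08; Secondary 14J26, 14G17, 16G20, 18G80}
\keywords{Exceptional collection, silting object, rational surface, positive characteristic, Kronecker module, noncommutative birational model}

\begin{abstract}
We prove that a smooth projective surface with a full exceptional collection is rational over its field of definition. The field is arbitrary, and may be imperfect of any characteristic. No condition is placed on the members of the collection. Over an algebraically closed field we prove more: a surface is rational as soon as some proper dg category that contains its derived category, and agrees with it over a dense open set, has a silting object. This stronger statement is special to dimension two. We show that the product of a Barlow surface with the projective line, which is not rationally connected, has such a noncommutative model with a full exceptional collection. The proof for surfaces studies the degeneracy curve of a generic map built from the resolutions of many general points, and uses neither generic smoothness nor lifting to characteristic zero.
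\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Exceptional collections and rationality}

Every rational surface over an algebraically closed field has a full exceptional collection \cite{Orl93}, and Orlov's conjecture for surfaces asserts the converse. The usual invariants cannot decide it. The Barlow surface has the Grothendieck group and the Hochschild homology of a del Pezzo surface, and it carries an exceptional collection of maximal length \cite{BGKS15}. In dimension at least four the analogous conjecture is false \cite[Theorem~1.4]{LZZ26}.

Positive characteristic adds difficulties of its own. A family of objects can vary although its Kodaira--Spencer map vanishes. A surface of general type can be unirational, so that covering a surface by rational curves proves nothing. Over a nonclosed field one must also pass from geometric rationality to rationality. Our first result covers all these cases.

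\begin{theorem}\label{thm:fields}
Let $X$ be a smooth projective geometrically connected surface over an arbitrary field $k$. If $\Db(X)$ has a full exceptional collection, then $X$ is rational over $k$.
\end{theorem}

\subsection{Noncommutative models}

The proof uses the ambient category only over a dense open subset of the surface. We make this precise as follows. Let $i\colon\Db(X)\to\cC$ be a fully faithful functor to a proper dg category. Since $\Db(X)$ is saturated, $i$ has a left adjoint $i^*$ and a right adjoint $i^!$. Applying $i^*$ to the counit $ii^!G\to G$ gives a natural morphism $i^!G\to i^*G$.

\begin{definition}\label{def:model}
The category $\cC$ is a \emph{model} of $X$ if there is a dense open subset $U\subset X$ over which $i^!G\to i^*G$ is an isomorphism for every $G\in\cC$.
\end{definition}

The derived categories of $X$, of its blowups and of its tame root stacks are models. So is any category obtained from $\Db(X)$ by gluing proper dg categories, on either side, along objects supported on $X\setminus U$.

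An object $T$ is \emph{presilting} if $\Hom(T,T[d])=0$ for all $d>0$, and \emph{silting} if in addition it generates the category. Tilting objects are silting, and so is the sum of suitable shifts of the members of a full exceptional collection.

\begin{theorem}\label{thm:models}
A smooth projective surface over an algebraically closed field of any characteristic is rational if and only if it has a model with a silting object.
\end{theorem}

Both theorems follow from a criterion in which only the generic skyscraper sheaf has to be generated. We write $x$ for the tautological point of $X$ over its function field $k(x)$.

\begin{theorem}\label{thm:ruled}
Let $X$ be a smooth projective surface over an algebraically closed field $k$, and let $T$ be a presilting object in a model of $X$. If $\cO_x\in\thick(T)$ over $k(x)$, then all plurigenera of $X$ vanish.
\end{theorem}

For instance, on a surface which is not ruled, the orthogonal of every exceptional collection has full support. The last result shows that Theorem~\ref{thm:models} does not extend to dimension three, even with rationality weakened to rational connectedness.

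\begin{theorem}\label{thm:threefold}
Let $S$ be the complex Barlow surface. The threefold $S\times\PP^1$ has a smooth proper model with a full exceptional collection.
\end{theorem}

We do not decide whether a smooth projective variety of dimension at least three with a full exceptional collection is rationally connected \cite[Conjecture~1.10]{LZZ26}. By Theorem~\ref{thm:threefold}, no argument that applies to all models can prove this.

\subsection{The method}

Resolve $\cO_x$ by shifts of $T$, and stop just before torsion appears at $x$. Take these partial resolutions at $N$ independent generic points $x_1,\dots,x_N$, and let $\varphi$ be a generic map to copies of their sum from copies of $T$, subject to vanishing in the skyscraper sheaves. For large $N$, one square block of $\varphi$ has a nonzero determinant that vanishes at $x_1$. This produces a curve through a generic point of $X$.

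If this curve depends on at least two parameters, we intersect it with an independent copy of itself. The presilting condition implies that every local extension class at an intersection point is induced by a global matrix. A Cayley--Bacharach argument then gives a moving curve of negative canonical degree. If the curve depends on one parameter, we apply a Hecke modification to the cone of $\varphi$. It shows that two points of the curve are linearly equivalent. This is proved on the normalized generic member of the family, over a separable extension of its field of definition, and so it excludes families of cuspidal rational curves such as quasi-elliptic fibrations.

\subsection{Relation to previous work}

Brown and Shipman proved the conjecture for strong collections of line bundles \cite{BS17}. Lin and Zhang proved it for all collections of line bundles, over any perfect field \cite[Theorem~1.2 and Appendix~A]{LZ26a}. Over $\mathbb C$ they also treated collections with one arbitrary member and collections in three blocks \cite[Theorem~1.3]{LZ26b}. Their study of the projections of general skyscraper sheaves in \cite{LZ26b} is the starting point of this paper. Vial passed from geometric rationality to rationality over perfect fields \cite[Theorem~3.7]{Via17}.

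We use the determinantal description of semistability \cite{DW00,DZ01}, in the spirit of \cite{ACK07}. The choice of lattices in Lemma~\ref{lem:bundles} is a form of Langton's argument \cite{Lan75}. The idea of deforming an object along a curve and invoking an openness property is close to arguments of Kawatani and Okawa \cite{KO18}. Theorem~\ref{thm:threefold} is a short application of an embedding theorem of Efimov \cite{Efi23}.

\subsection{Organization}

Sections~\ref{sec:models} and~\ref{sec:kronecker} contain the categorical and the linear-algebraic preliminaries. Section~\ref{sec:curve} constructs the curve, and Sections~\ref{sec:two} and~\ref{sec:one} treat the two cases. Section~\ref{sec:rational} deduces Theorems~\ref{thm:fields}, \ref{thm:models} and~\ref{thm:ruled}. Section~\ref{sec:three} proves Theorem~\ref{thm:threefold}.

\subsection{Conventions}

The field $k$ is algebraically closed, except in Theorem~\ref{thm:fields} and its proof. An exceptional object satisfies $\RHom(E,E)\simeq k$. Dg categories are pretriangulated and idempotent complete. Until Section~\ref{sec:three}, $X$ is a smooth projective surface and $K=k(X)$.

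For a field $F\supset k$ we write $F(x_1,\dots,x_N)$ for the function field of $X_F^N$, and $x_j$ for the tautological points. A prime divisor on $X_F$ is \emph{moving} if it dominates $X$. The local ring at its generic point then contains $K$. Every other prime divisor is the base change of a curve defined over $k$.

\section{Models and two-term objects}\label{sec:models}

Let $\cC$ be a model of $X$, with open set $U$. We omit $i$ from the notation and write $\cH^m(G)$ for the cohomology sheaves of $i^*G$. If $R$ is a field or a power series ring over a field containing $k$, then $\cC_R=\Perf(\cC\otimes R)$ contains $\Perf(X_R)$. The morphism $i^!\to i^*$ is an isomorphism over $U_R$, because this holds on generators. In this section the ground field may therefore be any extension of $k$.

\subsection{Local extension classes}

\begin{lemma}\label{lem:local}
Let $G,G'\in\cC$ and let $z\in U$ be a closed point. Let $\cF,\cF'$ be finitely generated $\cO_{X,z}$-modules whose supports meet only in $z$. Suppose that $\cF[-n]$ is a direct summand of $(i^*G)_z$ and that $\cF'[-n']$ is a direct summand of $(i^*G')_z$. Then each class in $\Ext^1(\cF,\cF')$, extended by zero to the other summands, is the stalk of a morphism $G\to G'[1+n'-n]$ whose stalks at the other points of $U$ vanish.
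\end{lemma}

\begin{proof}
The complex $\RHom(\cF,\cF')[n-n']$ has cohomology of finite length, and it is a summand of the stalk of $\mathcal R=R\mathcal Hom(i^*G,i^!G')$ at $z$. It is therefore a summand of the local cohomology $R\Gamma_z(\mathcal R)$. The class thus defines a morphism $i^*G\to i^!G'[1+n'-n]$ supported at $z$. Compose it with $G\to i^*G$ and $i^!G'\to G'$.
\end{proof}

Let $P$, $P_0$, $P_1$, $P_0'$, $P_1'$ lie in the additive closure of one presilting object. Put $L=\Cone(P_1\to P_0)$ and $L'=\Cone(P_1'\to P_0')$. The long exact sequences give
\begin{equation}\label{eq:vanishing}
 \Hom(P,L[d])=0\quad(d\ge1),\qquad \Hom(L,P[d])=0\quad(d\ge2),
\end{equation}
and a natural surjection
\begin{equation}\label{eq:arrows}
 \Hom(P_1,P_0')\twoheadrightarrow\Hom(L,L'[1]).
\end{equation}

\subsection{Imposing conditions at points}

Let $T$ be presilting. A \emph{weight triangle} for a rational point $z\in U$ is a triangle $\Omega\to Q\to\cO_z$ in which $Q$ is an iterated extension of objects of $\add T[l]$ with $l\le0$, and $\Omega$ is an iterated extension of objects of $\add T[l]$ with $l\ge0$.

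\begin{lemma}\label{lem:glue}
Let $\Omega_j\to Q_j\to\cO_{z_j}$ be weight triangles for finitely many rational points of $U$. There are a model $\cC^+\supset\cC$, with open set $U\setminus\{z_j\}_j$, and objects $Q_j^\sharp\in\cC^+$ such that
\[
 i^*Q_j^\sharp=i^*Q_j,\qquad \Hom(T,Q_j^\sharp)=\Hom(T,\Omega_j),
\]
and $T\oplus\bigoplus_jQ_j^\sharp$ is presilting.
\end{lemma}

\begin{proof}
Glue to $\cC$ mutually orthogonal exceptional objects $E_j$ with
\[
 \RHom(G,E_j)=\RHom(G,\cO_{z_j}),\qquad\RHom(E_j,G)=0\qquad(G\in\cC);
\]
see \cite[Section~4]{KL15}. For $\cC=\Db(X)$ and distinct points, this is the derived category of the blowup. Since $i^*E_j=0$ and $i^!E_j=\cO_{z_j}$, the result is a model.

Let $Q_j^\sharp$ be the fibre of $Q_j\to E_j$. For $G\in\cC$ we have $\RHom(G,Q_j^\sharp)=\RHom(G,\Omega_j)$ and $\RHom(Q_j^\sharp,G)=\RHom(Q_j,G)$. The complexes $\RHom(T,\Omega_j)$, $\RHom(Q_j,T)$ and $\RHom(Q_{j'},\Omega_j)$ have no cohomology in positive degrees. The same is true of $\RHom(E_{j'}[-1],Q_j^\sharp)=\RHom(E_{j'},E_j)$. Hence the sum is presilting.
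\end{proof}

\section{Kronecker modules and many general points}\label{sec:kronecker}

\subsection{Generic matrices}

A \emph{Kronecker module} $M=(M_0,M_1)$ with space of arrows $V$ is a linear map $V\otimes M_0\to M_1$ of finite-dimensional vector spaces. We call $M_0$ the source and $M_1$ the target. A $b\times a$ matrix $\varphi$ with entries in $V$ defines a map $M_0^a\to M_1^b$.

Fix a rational number $\lambda>0$. We say that $M$ is
\begin{itemize}
 \item \emph{wide} if $\dim M_1''<\lambda\dim M_0''$ for every nonzero quotient $M''$;
 \item \emph{square} if $\dim M_1'\ge\lambda\dim M_0'$ for every submodule $M'$, with equality for $M'=M$;
 \item \emph{tall} if $\dim M_1'>\lambda\dim M_0'$ for every nonzero submodule $M'$.
\end{itemize}
These conditions are open in families and are preserved by extensions. Grouping the Harder--Narasimhan factors of any module gives a wide submodule, a square middle factor and a tall quotient. This filtration is compatible with extension of the field.

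\begin{lemma}\label{lem:generic}
Given $\lambda$ and $d$, the following holds whenever $a/b=\lambda$ and $b$ is sufficiently divisible. Let $M$ be a Kronecker module over a field containing $k$, with $V$, $M_0$ and $M_1$ of dimension at most $d$.
\begin{enumerate}[(i)]
 \item If $M$ is square, then a generic $\varphi$ is invertible on $M$.
 \item If $M$ is wide, the matrices which are not surjective on $M$ form a subset of codimension at least two. If $M$ is tall, the same holds for those which are not injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Square modules are semistable. In every characteristic the semi-invariants of Kronecker modules are spanned by the determinants of matrices $\varphi$ \cite{DW00,DZ01}; see also \cite{ACK07}. So every square module inverts some matrix. The semistable loci are quasi-compact, so finitely many matrices suffice, and direct sums bring them to a common size. This proves (i).

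Let $M$ be wide, and let $0\ne\beta\in(M_1^\vee)^b$. Let $r_1$ be the dimension of the span of the components of $\beta$, and $r_0$ the dimension of the image of this span in $M_0^\vee$ under all arrows. Then $M$ has a quotient of dimension $(r_0,r_1)$, so $r_1<\lambda r_0$. The equation $\beta\varphi=0$ imposes $ar_0$ independent linear conditions on $\varphi$. The vectors $\beta$ with given $(r_0,r_1)$ depend on at most $br_1+d^2$ parameters. The codimension is therefore at least $b(\lambda r_0-r_1)-d^2$, which is at least two for large $b$. The tall case is dual.
\end{proof}

\subsection{Independent copies of a family of arrows}

Let $F\supset k$ be a field, and let $W$, $V$, $B$ be finite-dimensional vector spaces over $F$, $k(x)$, $F(x)$ respectively. Suppose that $(W\otimes_FF(x),B)$ is a Kronecker module with arrows $V\otimes_{k(x)}F(x)$. For a subspace $A\subset W$ put
\[
 \rho(A)=\dim_{F(x)}VA,
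\]
where $VA\subset B$ is the span of the images of $A$ under all arrows.

A \emph{greedy chain} $0=W_0\subset\dots\subset W_r=W$ is defined inductively. Among the subspaces $A\supsetneq W_{l-1}$ which minimize
\[
 \frac{\rho(A)-\rho(W_{l-1})}{\dim A-\dim W_{l-1}},
\]
choose $W_l$ of smallest dimension, and call the minimum $\lambda_l$. Then $\lambda_1\le\dots\le\lambda_r$.

Let $V_j$ and $B_j$ be obtained from $V$ and $B$ by substituting $x_j$ for $x$. Over $F(x_1,\dots,x_N)$ we get a Kronecker module
\[
 M(N)=\Bigl(W,\ \bigoplus_{j=1}^NB_j\Bigr),\qquad\text{with arrows }\ \bigoplus_{j=1}^NV_j .
\]

\begin{lemma}\label{lem:many}
Suppose that $VW=B\ne0$, and that $\rho(A)/\dim A\ge\rho(W)/\dim W$ for every nonzero $F$-subspace $A\subset W$. Let $w$ bound the dimensions of $W$ and $B$. If $N\ge w^4+w^2$, then $M(N)$ is square for $\lambda=N\rho(W)/\dim W$.
\end{lemma}

\begin{proof}
Take a greedy chain over $\overline F$. It defines a filtration of $M(N)$. We claim that the $l$-th factor is semistable, with ratio of dimensions $N\lambda_l$.

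Let $A$ be a subspace strictly between $W_{l-1}$ and $W_l$, over an algebraic closure of $F(x_1,\dots,x_N)$, and put $e=\dim A/W_{l-1}$. The field of definition $F_A$ of $A$ has transcendence degree at most $w^2$ over $\overline F$. Hence $x_j$ is generic over $F_A$ for all but at most $w^2$ indices $j$. For these indices $\dim V_jA=\rho(A)$. The value $\rho(A)$ is also attained by an $\overline F$-subspace, namely by a general point of the locus of $A$ in the Grassmannian. The choice of $W_l$ gives
\[
 \rho(A)-\rho(W_{l-1})\ge\lambda_le+1/w .
\]
The submodule of the $l$-th factor generated by $A$ thus has target of dimension at least $(N-w^2)(\lambda_le+1/w)$. Since $\lambda_le\le w$, this is at least $N\lambda_le$, which proves the claim.

If $N\lambda_1<\lambda$, the wide part of $M(N)$ therefore has source $W_l$ for some $l\ge1$. This subspace is defined over $\overline F$ and over $F(x_1,\dots,x_N)$. These fields are linearly disjoint over $F$, so it is defined over $F$. But $\rho(W_l)/\dim W_l<\lambda/N$, contrary to the hypothesis. Hence $N\lambda_l=\lambda$ for all $l$.
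\end{proof}

\section{A determinantal curve through a generic point}\label{sec:curve}

In Sections~\ref{sec:curve}--\ref{sec:one} we assume the hypotheses of Theorem~\ref{thm:ruled}. The sheaves $\cH^n(T)$ are defined over $k$, so they are free at every point that maps to the generic point of $X$.

\subsection{The first appearance of torsion}

\begin{lemma}\label{lem:first}
After a shift of $T$, there are a weight triangle $\Omega\to Q\to\cO_x$ over $k(x)$ and an integer $m$ with the following properties, where $V=\Hom(T,\Omega)$.
\begin{enumerate}[(i)]
 \item All stalks $\cH^n(Q)_x$ are torsion-free.
 \item The cokernel of $V\otimes\cH^m(T)_x\to\cH^m(Q)_x$ is not torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cO_x\in\thick(T)$, there is a finite tower $0\to\dots\to Q_{(l)}\to Q_{(l+1)}\to\dots\to\cO_x$ with $\Cone(Q_{(l)}\to Q_{(l+1)})\in\add T[l+1]$ \cite[Proposition~2.8]{IY18}. Shift $T$ so that $Q_{(1)}$ is the first term whose cohomology has torsion at $x$. Put $Q=Q_{(0)}$, and let $\Omega$ be the fibre of $Q\to\cO_x$. This is a weight triangle satisfying (i).

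There is a triangle $T'\to Q\to Q_{(1)}$ with $T'\in\add T$. The stalks $\cH^n(T')_x$ are free, so the cokernel of $\cH^m(T')_x\to\cH^m(Q)_x$ has torsion for some $m$. The map $T'\to Q$ factors through $\Omega$, and the cone of $T'\to\Omega$ is built from $\add T[l]$ with $l\ge1$. Hence every map $T\to\Omega$ factors through $T'$. So $\cH^m(T')$ and $V\otimes\cH^m(T)$ have the same image.
\end{proof}

Let $W$ and $B$ be the generic fibres of $\cH^m(T)$ and $\cH^m(Q)$. They are vector spaces over $K$ and $K(x)$. Choose a greedy chain $(W_l)$ over $K$. Let $\cI_l\subset\cH^m(Q)_x$ be the image of $V\otimes W_l\otimes_K\cO_{X,x}$, and let $\overline\cI_l$ be its saturation. Lemma~\ref{lem:first} says that $\cI_r\ne\overline\cI_r$. Let $\ell$ be the first index with $\cI_\ell\ne\overline\cI_\ell$, and put
\[
 S_0=W_\ell/W_{\ell-1},\qquad S_1=VW_\ell/VW_{\ell-1}.
\]
Then $S_1\ne0$, and
\begin{equation}\label{eq:drop}
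 V\otimes S_0\otimes_K\cO_{X,x}\longrightarrow\overline\cI_\ell/\overline\cI_{\ell-1}\quad\text{is not surjective.}
\end{equation}
From now on $\rho$ refers to the pair $(S_0,S_1)$. By the definition of the chain,
\begin{equation}\label{eq:stable}
 \rho(A)>\lambda_\ell\dim A\qquad\text{for every $K$-subspace }0\ne A\subsetneq S_0 .
\end{equation}

\subsection{The generic two-term object}

Choose $N$ so large that $N-1$ satisfies the bound of Lemma~\ref{lem:many} for the dimensions of $W$ and $B$, and that $(N-1)\lambda_l>N\lambda_\ell$ whenever $\lambda_l>\lambda_\ell$. Put
\[
 \lambda=N\lambda_\ell,\qquad F_0=k(x_1,\dots,x_N).
\]
Apply Lemma~\ref{lem:glue} over $F_0$ to the $N$ copies of our weight triangle. Put $Q^\sharp=\bigoplus_jQ_j^\sharp$ and $\bV=\Hom(T,Q^\sharp)=\bigoplus_jV_j$. Choose $a$ and $b$ as in Lemma~\ref{lem:generic}, with $d$ bounding $\dim\bV$ and the ranks of all $\cH^n(T)$ and $\cH^n(Q^\sharp)$. Let $\varphi$ be the generic $b\times a$ matrix with entries in $\bV$. It is defined over a purely transcendental extension $F=F_0(\varphi)$. Set
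\[
 L=\Cone\bigl(\varphi\colon T^a\longrightarrow(Q^\sharp)^b\bigr).
\]

The generic fibres of $\cH^m(T)$ and $\cH^m(Q^\sharp)$ form the Kronecker module $M=M(N)$. By Lemma~\ref{lem:many}, the factor of $M$ attached to $W_l/W_{l-1}$ is wide, square or tall according as $\lambda_l$ is less than, equal to or greater than $\lambda_\ell$. The remaining quotient has zero source and is tall. We obtain a filtration
\begin{equation}\label{eq:filtration}
 0=M^{-1}\subset M^0\subset M^1\subset\dots\subset M^h\subset M
\end{equation}
with $M^0$ wide, $M^s/M^{s-1}$ square for $1\le s\le h$, and $M/M^h$ tall. The sources of the $M^s$ are among the $W_l$, so they do not depend on the points $x_j$. Let $S=M^\sigma/M^{\sigma-1}$ be the factor with source $S_0$.

Let $\xi$ be the generic point of a moving prime divisor of $X_F$. Call $\xi$ \emph{good} if all $\cH^n(Q^\sharp)_\xi$ are torsion-free. In that case $(i^*L)_\xi$ is the direct sum of the shifted cones of the maps $\cH^n(\varphi)_\xi$. The stalks in degree $m$ form a lattice in $M$, which induces lattices in all subquotients of \eqref{eq:filtration}. Define
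\[
 I(\xi)=\{\,s:\ 0\le s\le h,\ \varphi\text{ is not surjective on the lattice of }M^s/M^{s-1}\}.
\]

\begin{lemma}\label{lem:curve}
\begin{enumerate}[(i)]
 \item At a good point $\xi$, the map $\varphi$ is split injective on the lattice of $M/M^h$.
 \item At a good point $\xi$, the cokernel of $\varphi$ on the lattice of $M^s$ is a torsion submodule of $\cH^m(L)_\xi$. It is nonzero if $s\in I(\xi)$.
 \item There is a moving prime divisor $\Gamma_1\ni x_1$ whose generic point $\xi_1$ is good and satisfies $\sigma\in I(\xi_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\xi_0$ be the image of $\xi$ in $X_{F_0}$. If $\xi_0$ is the generic point, then $\xi$ is a point of codimension one in the space of matrices over $\kappa(\xi_0)$, and Lemma~\ref{lem:generic}(ii) applies. Otherwise $\varphi$ is generic over $\kappa(\xi_0)$. This field has transcendence degree $2N-1$ over $K$, so some $N-1$ of the points $x_j$ are independent generic points over $K$. Keep only their summands in the target. The reduction of the lattice becomes the module $M/M^h$ formed with $N-1$ points, which is tall by the choice of $N$. So $\varphi$ is injective on the reduction.

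(ii) By Lemma~\ref{lem:generic}, $\varphi$ is generically surjective on $M^s$ and generically injective on $M/M^s$. Apply the snake lemma.

(iii) The stalks $\cH^n(Q^\sharp)_{x_1}$ are torsion-free. For the first summand this is Lemma~\ref{lem:first}(i), and for the others it holds because $x_1$ is generic over $k(x_j)$. The reflexive hull of the induced lattice in the target of $S$ is free over the regular local ring at $x_1$. So $\varphi$ defines on $S$ a square matrix over this ring. Its determinant is nonzero because $S$ is square, and it is not a unit by \eqref{eq:drop}. Let $\Gamma_1$ be a component of its zero divisor. It is moving because it contains $x_1$.
\end{proof}

Take a geometric irreducible component of $\Gamma_1$, with its reduced structure. Let $\delta\ge1$ be the transcendence degree over $k$ of the residue field of its point in the Hilbert scheme of $X$. Thus $\delta$ is the number of parameters on which the curve depends.

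\section{Curves depending on at least two parameters}\label{sec:two}

In this section we assume $\delta\ge2$. Let $\wt x_j$, $\wt\varphi$, $\wt F$, $\wt L$ and so on denote an independent copy of the data of Section~\ref{sec:curve}. We work over the fraction field $\FF$ of $F\otimes_k\wt F$, in the model obtained by applying Lemma~\ref{lem:glue} to all $2N$ points. Every statement has a counterpart with the two copies exchanged.

\subsection{Intersections of the two copies}

\begin{lemma}\label{lem:meet}
Let $\wt\xi$ be the generic point of a moving prime divisor of $X_{\wt F}$. There is a closed point of $X_\FF$ lying over both $\xi_1$ and $\wt\xi$. If $G_1$ and $G$ are modules of finite length over $\cO_{\xi_1}$ and $\cO_{\wt\xi}$, then
\[
 G_1\otimes_KG\longrightarrow(G_1\otimes_KG)\otimes_{F\otimes\wt F}\FF
\]
is injective.
\end{lemma}

\begin{proof}
The ring $\kappa(\xi_1)\otimes_K\kappa(\wt\xi)$ is nonzero and has no embedded primes. For both assertions it suffices to show that its minimal primes lie over the zero ideal of $F\otimes\wt F$.

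Let $q$ be the transcendence degree of $F$ over $k$. The residue field of a minimal prime has transcendence degree $2(q+1)-2=2q$. It is generated by a compositum $F'$ of $F$ and $\wt F$ and by a point lying on both curves. Suppose that $F'$ has transcendence degree less than $2q$. Then this degree is $2q-1$ and the point is transcendental over $F'$, so the two curves have a common geometric component. Its field of definition is algebraic over each of $F$ and $\wt F$, and has transcendence degree $\delta\ge2$. Hence $F'$ has transcendence degree at most $2q-2$, a contradiction.
\end{proof}

A closed point as in the lemma lies in $U$ and is none of the points $x_j$, $\wt x_j$. So Lemma~\ref{lem:local} applies to it.

\begin{lemma}\label{lem:unique}
The generic point $\xi$ of every moving prime divisor of $X_F$ is good, and $I(\xi)\subset\{\sigma\}$.
\end{lemma}

\begin{proof}
A perfect complex over a discrete valuation ring is a sum of shifts of cyclic modules. Suppose that the cohomology of $\wt Q^\sharp$ has torsion at $\wt\xi$. The cohomology of $L$ has torsion at $\xi_1$. At a point over $\xi_1$ and $\wt\xi$, two cyclic torsion summands have nonzero $\Ext^1$ in both directions. Lemma~\ref{lem:local} gives nonzero morphisms $\wt Q^\sharp\to L[d]$ and $L\to\wt Q^\sharp[2-d]$ for some $d$. By \eqref{eq:vanishing} the first requires $d\le0$ and the second requires $d\ge1$. So all points are good.

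Next, let $z$ be a closed point over generic points $\xi$ and $\wt\xi$ of moving divisors, with $I(\xi)$ and $I(\wt\xi)$ nonempty. We claim that
\begin{equation}\label{eq:levels}
 \max I(\wt\xi)\le\min I(\xi).
\end{equation}
Suppose instead that $s=\min I(\xi)<\wt s=\max I(\wt\xi)$. Let $\gamma$ and $\wt\gamma$ be uniformizers at $\xi$ and $\wt\xi$.

By Lemma~\ref{lem:curve}(ii) there is a relation $\varphi\alpha=\gamma c$ in the lattice of $M^s$ such that $c$ is nonzero in $\cH^m(L)_\xi$. The reduction of $\alpha$ is a class in the derived fibre of $L$. It has a nonzero component in the derived fibre of some summand $\cO/\gamma^e$.

By Lemma~\ref{lem:curve}(i) and the maximality of $\wt s$, the map $\wt\varphi$ is split injective on the lattice of $\wt M/\wt M^{\wt s}$. So there is a $\kappa(\wt\xi)$-valued functional $\beta$ on the target lattice which kills the image of $\wt\varphi$ and the target of $\wt M^{\wt s-1}$, but not the target of $\wt M^{\wt s}$. By Lemma~\ref{lem:curve}(ii) it is nonzero on some summand $\cO/\wt\gamma^{\wt e}$ of the cokernel.

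Apply Lemma~\ref{lem:local} at $z$ to the generator of $\Ext^1(\cO/\gamma^e,\cO/\wt\gamma^{\wt e})$. We get $f\colon L\to\wt L[1]$ with $\beta f\alpha\ne0$ on derived fibres at $z$. By \eqref{eq:arrows}, $f$ is induced by a matrix $u$ with entries in $\wt\bV$. Such a matrix sends the source of $M^s$ to the target of $\wt M^s$, which is killed by $\beta$. This contradiction proves \eqref{eq:levels}.

Finally, $\sigma\in I(\xi_1)$. Apply \eqref{eq:levels} to the pairs $(\xi_1,\wt\xi)$ and $(\xi,\wt\xi_1)$, which meet by Lemma~\ref{lem:meet}. The first gives $\max I\le\sigma$ and the second gives $\min I\ge\sigma$.
\end{proof}

\subsection{A determinantal sheaf without fixed part}

\begin{lemma}\label{lem:bundles}
There are a sequence of point blowups $Y\to X$ over $k$, a vector bundle $\cP$ on $Y$ and a vector bundle $\cQ$ on $Y_{F_0}$ with the following properties.
\begin{enumerate}[(i)]
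 \item The generic fibres of $\cP$ and $\cQ$ form the module $S$, the arrows in $\bV$ map $\cP$ to $\cQ$, and along moving divisors the stalks are the lattices defined above.
 \item The divisor $\Gamma$ of the determinant of $\varphi\colon\cP^a\to\cQ^b$ on $Y_F$ has only moving components and contains no point of $Y(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the union of the finitely many moving prime divisors with $I(\xi)\ne\emptyset$. It has no component in common with its independent copy. Blowing up a $k$-point on it lowers the intersection number of the two strict transforms. After finitely many blowups we reach a surface $Y$ on which it contains no $k$-point.

A vector bundle on a smooth surface is determined by its lattices along prime divisors. We choose a bundle $\cP$ on $Y$ with generic fibre $S_0$ and a bundle $\cB$ on $Y_{k(x)}$ with generic fibre $S_1$, and put $\cQ=\bigoplus_j\cB_j$. The lattices along moving divisors are prescribed. Any choice of the others leaves finitely many curves $C\subset Y$ along which an arrow has a pole or $\det\varphi$ is not a unit. We correct the choice along each of them.

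For a lattice $\cP_C\subset S_0$ over $\cO_{Y,C}$, let $\cB_C\subset S_1$ be the lattice generated by $V\cP_C$. Write $[\,\cdot\,]$ for the length of a lattice relative to a fixed one. Up to a constant, the order of $\det\varphi$ along $C$ is $bN([\cB_C]-\lambda_\ell[\cP_C])$. This order is a nonnegative integer, and we choose $\cP_C$ to minimize it.

Let $A$ be a $k(C)$-subspace of the reduction of $\cP_C$, and let $\bar\rho(A)$ be the dimension of $VA$ in the reduction of $\cB_C$. Replacing $\cP_C$ by the preimage of $A$ changes the order by at most $bN(\bar\rho(A)-\lambda_\ell\dim A)$. By minimality $\bar\rho(A)\ge\lambda_\ell\dim A$. Lemma~\ref{lem:many}, over the field $k(C)$, shows that the reduction of $(\cP,\cQ)$ along $C$ is square. By Lemma~\ref{lem:generic}(i), $\det\varphi$ is a unit along $C$.
\end{proof}

Define a pure sheaf $\cL$ supported on $\Gamma$ by
\begin{equation}\label{eq:resolution}
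 0\longrightarrow\cP^a\xrightarrow{\ \varphi\ }\cQ^b\longrightarrow\cL\longrightarrow0 .
\end{equation}
Its independent copy $\wt\cL$ is the cokernel of $\wt\varphi\colon\cP^a\to\wt\cQ^b$, with the same bundle $\cP$.

\begin{lemma}\label{lem:interpolation}
Every class in $\Ext^1_Y(\cL,\wt\cL)$ is a composite
\[
 \cL\longrightarrow\cP^a[1]\xrightarrow{\ u\ }\wt\cQ^b[1]\longrightarrow\wt\cL[1],
\]
where $u$ is a matrix with entries in $\wt\bV\otimes\FF$.
\end{lemma}

\begin{proof}
The group is the sum of the local $\Ext^1$ groups at the points $z\in\Gamma\cap\wt\Gamma$. Each such $z$ lies over generic points $\xi$ of $\Gamma$ and $\wt\xi$ of $\wt\Gamma$. Indeed, if $z$ were algebraic over $F$, it would be independent of $\wt F$. Then $\wt\Gamma$ would contain the closure of the image of $z$ in $Y$, and hence a $k$-point. In particular $Y\to X$ is an isomorphism near $z$, and Lemma~\ref{lem:local} applies there.

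By Lemmas~\ref{lem:unique} and~\ref{lem:curve}(i), at $\xi$ the map $\varphi$ is surjective on $M^{\sigma-1}$ and split injective on $M/M^\sigma$. The first fact gives a section $\iota$ of the projection from the cone of $\varphi$ on $M^\sigma$ to its cone on $S$. The second gives a retraction $\pi$ from the cone on $M/M^{\sigma-1}$ to the cone on $S$. Together they exhibit $\cL_\xi[-m]$ as a summand of $(i^*L)_\xi$. Define $\wt\iota$ and $\wt\pi$ in the same way.

By Lemma~\ref{lem:local}, a class in $\Ext^1(\cL_z,\wt\cL_z)$ comes from a morphism $L\to\wt L[1]$ which vanishes at the other intersection points. By \eqref{eq:arrows} this morphism is induced by a matrix $u$. As $u$ respects the filtrations \eqref{eq:filtration}, at every intersection point $\wt\pi u\iota$ is the class induced by $u\colon\cP^a\to\wt\cQ^b$.
\end{proof}

\subsection{The canonical degree}

\begin{proposition}\label{prop:CB}
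One has
\[
 \Hom(\cP,\wt\cL)\ne0,\qquad\Ext^1(\cP,\wt\cL)=0,\qquad\Hom(\cP,\wt\cL\otimes\omega_Y)=0 .
\]
Consequently $K_Y\cdot\wt\Gamma<0$, and all plurigenera of $X$ vanish.
\end{proposition}

\begin{proof}
The curves $\Gamma$ and $\wt\Gamma$ meet, so the first assertion follows from Lemma~\ref{lem:interpolation}.

Let $\bK$ be the function field of $Y_F$. Below, $\cG$ is a pure sheaf supported on $\wt\Gamma$ and defined over $\wt F$, and $G$ is the sum of its generic stalks, viewed as a $K$-vector space. Since $\bK/K$ is a regular extension, $\bK\otimes_KG$ embeds in the generic stalks of $\cG$ over $\FF$. We will use the following consequence of \eqref{eq:stable}. For a $K$-subspace $A\subset S_0$,
\begin{equation}\label{eq:test}
 (\bV A)^b\subset\varphi(A^a\otimes_K\bK)\quad\Longrightarrow\quad A=0\ \text{ or }\ A=S_0 .
\end{equation}
Indeed, the inclusion gives $bN\rho(A)\le a\dim A=bN\lambda_\ell\dim A$.

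\emph{The vanishing of $\Ext^1(\cP,\wt\cL)$.} By Lemma~\ref{lem:interpolation} the map $\Ext^1(\cL,\wt\cL)\to\Ext^1(\cQ^b,\wt\cL)$ is zero. So $\Ext^1(\cQ^b,\wt\cL)\to\Ext^1(\cP^a,\wt\cL)$ is injective. Put $\cG=\mathcal Ext^1(\wt\cL,\omega_Y)$. By Serre duality,
\begin{equation}\label{eq:surj-one}
 \varphi\colon H^0(\cP\otimes\cG)^a\longrightarrow H^0(\cQ\otimes\cG)^b\quad\text{is surjective,}
\end{equation}
and we must show that $H^0(\cP\otimes\cG)=0$.

Let $A\subset S_0$ be the smallest $K$-subspace such that all sections $s$ of $\cP\otimes\cG$ over $\wt F$ lie in $A\otimes_KG$. Suppose that $A\ne0$. For every column $u\in\bV^b$, the section $us$ lies in the image of \eqref{eq:surj-one}. Hence $uA\subset\varphi(A^a\otimes\bK)$, and \eqref{eq:test} gives $A=S_0$. Moreover $us$ vanishes in $\cL\otimes\cG$. By Lemma~\ref{lem:meet} it vanishes in $\cL_{\xi_1}\otimes_KG$. As $A=S_0$, every $u$ therefore maps $\cP$ to zero in $\cL_{\xi_1}$. So all matrices induce the zero class in the nonzero group $\Ext^1(\wt\cL_z,\cL_z)$ at a point $z\in\Gamma_1\cap\wt\Gamma$. This contradicts Lemma~\ref{lem:interpolation} with the copies exchanged.

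\emph{The vanishing of $\Hom(\cP,\wt\cL\otimes\omega_Y)$.} By the exchanged form of Lemma~\ref{lem:interpolation}, every class in $\Ext^1(\wt\cL,\cL)$ lifts to $\Ext^1(\wt\cL,\cQ^b)$. So $\Ext^2(\wt\cL,\cP^a)\to\Ext^2(\wt\cL,\cQ^b)$ is injective. Now put $\cG=\wt\cL\otimes\omega_Y$. By Serre duality,
\begin{equation}\label{eq:surj-two}
 \text{every map }\cP^a\to\cG\text{ factors through }\varphi .
\end{equation}

Let $A\subset S_0$ be the common kernel of the maps $\cP\to\cG$ defined over $\wt F$. Suppose that $A\ne S_0$. A map $\tau\colon\cQ^b\to\cG$ kills $(\bV A)^b$, since $\tau u$ is a map from $\cP$ to $\cG$ for every $u\in\bV^b$. By \eqref{eq:surj-two}, every map $\cP^a\to\cG$ kills $\varphi^{-1}((\bV A)^b)$. This space is therefore contained in $A^a\otimes\bK$, and \eqref{eq:test} gives $A=0$. By \eqref{eq:surj-two} again, every map $\cP^a\to\cG$ vanishes as a section of $\coker(\varphi^\vee)\otimes\cG$. By Lemma~\ref{lem:meet} it vanishes in $\coker(\varphi^\vee)_{\xi_1}\otimes_KG$. As $A=0$, all of $(S_0^\vee)^a$ maps to zero in $\coker(\varphi^\vee)_{\xi_1}$. So this cokernel is zero, which is absurd because $\Gamma_1\subset\Gamma$.

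\emph{Conclusion.} The three assertions and Riemann--Roch give
\[
 -\rk(\cP)\,K_Y\cdot\wt\Gamma=\chi(\cP,\wt\cL)-\chi(\cP,\wt\cL\otimes\omega_Y)>0 .
\]
A pluricanonical divisor defined over $k$ would have no component in common with $\wt\Gamma$, and so would meet it nonnegatively.
\end{proof}

\section{Curves depending on one parameter}\label{sec:one}

In this section we assume $\delta=1$. Let $t$ be the Hilbert point of a reduced geometric component of $\Gamma_1$, and let $C$ be a smooth open part of its closure over $k$. Let $\mathcal D\to C$ be the corresponding family of curves. Its generic fibre is geometrically integral. A tangent vector to $C$ gives a nonzero normal vector field on the curve, so the dominant map $\mathcal D\to X$ is separable.

The curve $\mathcal D_t$ contains the generic point $x_1$, so $k(t,x_1)=k(\mathcal D)$. Hence $F_1=k(t,x_1,\dots,x_N)$ is finite over $F_0$ and is a regular extension of $k(C)$. Let $Z$ be the base change to $F_1$ of the normalized generic fibre of $\mathcal D\to C$. It is a normal projective curve, and it stays normal over every separable extension of $F_1$.

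\subsection{A line bundle independent of the matrix}

Choose an affine open set $U^\circ\subset U_{F_1}$ which meets $\mathcal D_t$, avoids the $x_j$, and on which all $\cH^n(T)$ and $\cH^n(Q^\sharp)$ are free. This is possible because $\xi_1$ is good. We may assume that $Z^\circ=\mathcal D_t\cap U^\circ$ is smooth, and we regard it as an open subset of $Z$.

For each $n$, the restrictions of $\cH^n(T)$ and $\cH^n(Q^\sharp)$ to $Z^\circ$ form a family of Kronecker modules. After shrinking $U^\circ$, its generic wide part, square factor and tall quotient are given by subbundles and their quotients, and the first and the last are wide and tall at every point.

For an object $G$ over an extension $F'$ of $F_1$, define a line bundle on $Z^\circ_{F'}$ by
\[
 \Delta_n(G)=\det\bigl(\cH^n(i^*G\otimes^L\cO_{Z^\circ})/\mathrm{torsion}\bigr).
\]

\begin{lemma}\label{lem:pinned}
There is a line bundle $\Delta_n$ on $Z^\circ$ with the following property. If $\psi\colon T^a\to(Q^\sharp)^b$ is defined over $F'$ and its coefficients are algebraically independent over $F_1$, then $\Delta_n(\Cone\psi)$ is the base change of $\Delta_n$.
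\end{lemma}

\begin{proof}
The $n$-th cohomology of the restriction of the cone to $Z^\circ$ is the sum of the cokernel of $\psi$ in degree $n$ and its kernel in degree $n+1$. By Lemma~\ref{lem:generic}, $\psi$ is generically invertible on the square factors. Since $Z^\circ$ is a curve, the codimension bound in that lemma shows that $\psi$ is surjective on the wide parts and injective on the tall quotients at every point. So the cokernel modulo torsion is the cokernel on the tall quotient, and the kernel is the kernel on the wide part. The determinants of these two bundles are determined by the sources and targets alone.
\end{proof}

\subsection{A Hecke modification}

By Lemma~\ref{lem:curve}, $\cH^m(L)$ has torsion along $Z^\circ$. Over $F_1(\varphi)$ we can therefore find an affine open set $U_1\subset U^\circ$ meeting $Z^\circ$, an equation $\gamma$ of $Z^\circ$ in $U_1$, and a decomposition
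\begin{equation}\label{eq:summand}
 i^*L|_{U_1}\simeq(\cO/\gamma^e)[-m]\oplus L_1,\qquad e\ge1 .
\end{equation}
We may also assume that there is a function $v$ on $U_1$ which is \'etale on $Z^\circ\cap U_1$.

Let $F_2$ be the function field of $Z$ over $F_1(\varphi)$, and let $z\in Z(F_2)$ be the tautological point. Put $R=F_2[[\varepsilon]]$ and $F_3=F_2((\varepsilon))$. Let $z'\in Z(R)$ be the point which reduces to $z$ and satisfies $v(z')=v(z)+\varepsilon$.

\begin{lemma}\label{lem:hecke}
There is a matrix $\psi$ over $R$, reducing to $\varphi$, such that on $Z^\circ_{F_3}$
\[
 \Delta_m(\Cone\psi)\simeq\Delta_m(L)\otimes\cO(z'-z).
\]
\end{lemma}

\begin{proof}
Let $\cO_e=\cO/\gamma^e$ be the structure sheaf of the thickened curve in $(U_1)_R$. Let $D$ and $D'$ be the connected components through $z$ of its Cartier divisors $v=v(z)$ and $v=v(z')$. They are finite and flat over the complete ring $R$, hence closed in $X_R$, and they have the same special fibre. By the definition of a model, morphisms in either direction between an object of $\cC^+_R$ and a perfect complex supported on $D\cup D'$ can be computed on $U_1$.

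The decomposition \eqref{eq:summand} thus gives a morphism $L\otimes R\to\cO_D[-m]$. Let $L^-$ be its fibre. Over $U_1$ it is $\cO_e(-D)[-m]\oplus L_1$. The inclusion $\cO_e(-D)\subset\cO_e(D'-D)$ defines an extension class, and hence a morphism
\[
 \cO_e(D'-D)|_{D'}[-m-1]\longrightarrow L^- .
\]
Let $L'$ be its cone. The special fibre of $L'$ is $L$. Over $U_1$ the maps $L\otimes R\leftarrow L^-\to L'$ are the sums of the identity of $L_1$ and of the inclusions $\cO_e\supset\cO_e(-D)\subset\cO_e(D'-D)$, and outside $D\cup D'$ they are isomorphisms. So the generic fibre of $L'$ has $\Delta_m(L')\simeq\Delta_m(L)\otimes\cO(z'-z)$.

It remains to write $L'$ as a cone. Morphism complexes in $\cC^+_R$ are perfect over $R$. Since $\Hom(Q^\sharp,L[1])=0$, the map $(Q^\sharp)^b\to L$ lifts to $L'$. The fibre of the lift has special fibre $T^a$. Since $\Hom(T,T[1])=0$, the identity of $T^a$ lifts to a map from $T^a\otimes R$ to this fibre. That map is an isomorphism by Nakayama's lemma. Hence $L'\simeq\Cone\psi$ for a lift $\psi$ of $\varphi$.
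\end{proof}

\begin{proposition}\label{prop:pencil}
The curve $Z$ is smooth of genus zero, and all plurigenera of $X$ vanish.
\end{proposition}

\begin{proof}
The coefficients of $\psi$ are algebraically independent over $F_1$, because their reductions are. Lemmas~\ref{lem:pinned} and~\ref{lem:hecke} show that $\cO(z'-z)$ is trivial on $Z^\circ_{F_3}$. The extension $F_3/F_1$ is regular, so $Z_{F_3}$ is normal. Hence $z'-z$ is linearly equivalent to a Cartier divisor $E$ of degree zero supported on $Z\setminus Z^\circ$, and $E$ is defined over $F_1$.

Let $\varepsilon$ specialize to zero. By semicontinuity $\cO(-E)$ has a nonzero section, so it is trivial. Thus the distinct rational points $z$ and $z'$ are linearly equivalent on a normal projective curve, and $Z_{F_3}\simeq\PP^1$. The normalized generic fibre of $\mathcal D\to C$ is therefore a smooth conic. So $X$ is separably dominated by a ruled surface, and pluricanonical forms on $X$ pull back injectively to it.
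\end{proof}

\begin{remark}
Over an algebraic closure of $F_1$ the argument would show only that the geometric generic member of $\mathcal D$ has rational normalization. This also holds for a quasi-elliptic fibration. It is the separability of all the extensions of $k(C)$ used above that excludes such cases.
\end{remark}

\section{Rationality}\label{sec:rational}

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
Apply Proposition~\ref{prop:CB} if $\delta\ge2$, and Proposition~\ref{prop:pencil} if $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
A rational surface has a full exceptional collection $(E_1,\dots,E_n)$ \cite{Orl93}, and $\bigoplus_jE_j[jc]$ is silting for $c\gg0$.

Conversely, let $\cC$ be a model with a silting object. By Theorem~\ref{thm:ruled} the plurigenera of $X$ vanish. By Enriques' theorem, which holds in every characteristic \cite{Mum69}, $X$ is birational to $C\times\PP^1$ for a smooth projective curve $C$. The group $K_0(\cC)$ is finitely generated \cite[Theorem~2.27]{AI12}. Hence so are its summand $K_0(X)$ and the quotient $\Pic(X)$ of $K_0(X)$. But $\Pic(X)$ contains the $k$-points of the Jacobian of $C$. Therefore $C\simeq\PP^1$.
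\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
The collection stays full and exceptional on $\overline X=X_{\bar k}$. So $\overline X$ is rational by Theorem~\ref{thm:models}, and it has a birational morphism to $\PP^2$ or to a Hirzebruch surface. The members of the collection generate $K_0(\overline X)$. Taking determinants shows that $\Pic(X)\to\Pic(\overline X)$ is surjective.

In the first case the pullback of $\cO(1)$ is defined over $k$, and its sections give a birational morphism $X\to\PP^2_k$. In the second case the class of a fibre is defined over $k$, and its sections give a morphism $X\to\PP^1_k$ whose generic fibre is a smooth conic. The class of a section is also defined over $k$. So the conic has a line bundle of degree one and is a projective line. In both cases $X$ is rational over $k$.
\end{proof}

\section{A threefold with a model generated by exceptional objects}\label{sec:three}

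Efimov proved that a smooth proper dg category whose diagonal bimodule has class zero in $K_0$ embeds fully faithfully in a proper dg category with a full exceptional collection \cite{Efi23}. The derived category of the Barlow surface $S$ is generated by a phantom and eleven exceptional line bundles \cite{BGKS15}. The Chow motive of $S$ is of Lefschetz type, so the phantom has trivial K-motive \cite{GO13}, and Efimov's theorem applies to it. Gluing the line bundles to the resulting category, we obtain an admissible embedding of $\Db(S)$ in a proper dg category $\cC_0$ with a full exceptional collection.

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
Write $\cC_0=\langle\cN_1,\Db(S)\rangle=\langle\Db(S),\cN_2\rangle$. Let $g_1\colon\cN_1\to\Db(S)$ be the restriction of the left adjoint of the embedding, and $g_2\colon\cN_2\to\Db(S)$ that of the right adjoint. On $X=S\times\PP^1$ put
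\[
 G_1(n)=g_1(n)\boxtimes\cO_0[-1],\qquad G_2(n)=g_2(n)\boxtimes\cO_\infty .
\]
Let $\cC=\langle\cN_1,\Db(X),\cN_2\rangle$ be the gluing in which, for $n_1\in\cN_1$, $A\in\Db(X)$ and $n_2\in\cN_2$,
\begin{gather*}
 \RHom(n_1,A)=\RHom_X(G_1n_1,A),\qquad\RHom(A,n_2)=\RHom_X(A,G_2n_2),\\
 \RHom(n_1,n_2)=\RHom_X(G_1n_1,G_2n_2)\simeq0 .
\end{gather*}
We have $i^*n_1=G_1n_1$, $i^!n_2=G_2n_2$ and $i^!n_1=i^*n_2=0$. All these objects vanish on $U=S\times\mathbb G_m$, so $\cC$ is a model of $X$.

Refine the decomposition to
\[
 \cC=\bigl\langle\cN_1,\ \Db(S)\boxtimes\cO(-1),\ \Db(S)\boxtimes\cO,\ \cN_2\bigr\rangle .
\]
Since $\RHom(\cO_0[-1],\cO(-1))=\mathbb C$, the first two components are glued by the same bimodule as in $\cC_0=\langle\cN_1,\Db(S)\rangle$. Since $\RHom(\cO,\cO_\infty)=\mathbb C$, the last two are glued as in $\cC_0=\langle\Db(S),\cN_2\rangle$. Hence $\cC=\langle\cC_0,\cC_0\rangle$ has a full exceptional collection, and in particular it is smooth.
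\end{proof}

\end{document}
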